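\documentclass[10pt]{article}
\usepackage[english]{babel}
\usepackage{latexsym,amsfonts,amsmath,enumerate,amsthm,amssymb}
\title{\sc {\huge Hilbert geometries with large isometry groups}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\let\epsilon=\varepsilon
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Isom}{\mathrm{Isom}}
\newcommand{\Coll}{\mathrm{Coll}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ol}{\overline}

\begin{document}
\maketitle

{\sc Abstract.-} We show that the isometry group of a Hilbert geometry acts
cocompactly if and only if the cone over the geometry is a direct sum of
homogeneous cones and divisible cones. In particular, an indecomposable
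quasi-homogeneous convex set is homogeneous or divisible. We also prove that an
indecomposable Hilbert geometry with a quotient of finite volume is symmetric or
has a discrete isometry group, and that the holonomy of the quotient is strongly
irreducible. As an application, we obtain Markus's conjecture for convex affine
manifolds of every dimension.\\
\mbox{}

{\sc AMS Classification (2020):} 53C60, 22F50, 52A20, 57N16\\

\section{Introduction}\label{sec:1}

Let $X\subseteq\R^n$ be open, bounded and convex. The \emph{Hilbert distance}
$d_X(x,y)$ is the logarithm of the cross-ratio of $x$, $y$ and the two points
where the line through them leaves $X$. The group $\Coll(X)$ of collineations
preserving $X$ is a subgroup of the isometry group $\Isom(X)$. We write
$C_X\subseteq\R^{n+1}$ for the open cone over $X\times\{1\}$, and call $X$
\emph{indecomposable} if $C_X$ is not a direct sum of two smaller cones.

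De la Harpe \cite{dlH} asked how $\Isom(X)$ compares with $\Coll(X)$, and in
particular whether they are transitive for the same sets $X$. Lemmens and Walsh
\cite{LW} answered his questions for polyhedra and conjectured the general
answer. Their conjecture was proved by Walsh \cite{Wa}; see also \cite{MT,Sp}.
The index of $\Coll(X)$ in $\Isom(X)$ is at most two, and it equals two exactly
when $C_X$ is symmetric and not Lorentzian.

This identifies the isometries, but it does not say which geometries have many of
them. The transitive case is covered by Vinberg's classification \cite{Vi} of the
\emph{homogeneous} cones. The next case is that of the \emph{quasi-homogeneous}
sets, on which $\Isom(X)$, or equivalently $\Coll(X)$, acts cocompactly. Their
study goes back to Benz\'ecri \cite{Bz}. Apart from the homogeneous sets, the
basic examples are the \emph{divisible} sets, on which a discrete group of
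collineations acts cocompactly. Non-homogeneous ones were found by Kac and Vinberg
\cite{KV}. If $X$ is indecomposable and divisible, then the dividing group is
strongly irreducible by a theorem of Vey \cite{Ve}, and Benoist \cite{Be} showed
that either $C_X$ is symmetric or $\Coll(X)$ is discrete.

Much less is known when no discrete group is given. The group may then be
disconnected, non-unimodular and reducible all at once. Jo \cite{Jo} treated
strictly convex sets and affine domains of small dimension. Whether an
indecomposable quasi-homogeneous set can be neither homogeneous nor divisible has,
to our knowledge, remained open; see the survey \cite{Ma} for the problem and its
background. Our first theorem settles it.

\begin{theorem}\label{thm:1.1}
The isometry group of a Hilbert geometry $(X,d_X)$ acts cocompactly if and only if
\[
C_X=H\oplus C_{X_1}\oplus\dots\oplus C_{X_r},\qquad r\geq0,
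\]
where $H$ is a homogeneous cone, possibly absent, and each $X_i$ is an
indecomposable Hilbert geometry whose isometry group is discrete and acts
cocompactly. In particular, an indecomposable quasi-homogeneous convex set is
homogeneous or divisible.
\end{theorem}

Thus homogeneous and divisible pieces can be combined only by direct sums. Up to
finite index, $\Isom(X)$ is the quotient of
$\Aut(H)\times\prod_i(\R_{>0}\times\Coll(X_i))$ by the scalars. The simplex, whose
isometry group is computed in \cite{LW}, is the case where $r=0$ and $H$ is an
orthant.

Our second theorem extends the above results of Vey and Benoist from compact
quotients to quotients of finite volume. No strict convexity or smoothness is
assumed.

\begin{theorem}\label{thm:1.2}
Let $X$ be an indecomposable Hilbert geometry, and let $\Gamma\subseteq\Coll(X)$
be a discrete group such that $X/\Gamma$ has finite volume. Then no finite-index
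subgroup of $\Gamma$ preserves a non-empty proper projective subspace. Moreover,
either $C_X$ is symmetric or $\Isom(X)$ is discrete.
\end{theorem}

Non-discrete cocompact groups arise naturally from affine manifolds. A closed
affine manifold is \emph{convex} if it is a quotient $\Omega/\Gamma$ of an open
convex set $\Omega\subseteq\R^n$ by a group of affine maps acting freely and
properly. It is \emph{complete} if $\Omega=\R^n$. Markus conjectured that every
closed affine manifold with a parallel volume form is complete. Jo and Kim
\cite{JK} proved this for convex manifolds of dimension at most five.

\begin{corollary}\label{cor:1.3}
Every closed convex affine manifold with a parallel volume form is complete.
\end{corollary}

The main step, in Section~\ref{sec:3}, is a Levi-type decomposition of a group
that preserves a face of the cone. It is obtained by conjugating the group along a
ray that points to the face. Rescaling towards a face is an idea of Benz\'ecri
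\cite{Bz}, and decompositions of a similar kind are known for $\mathrm{CAT}(0)$
spaces \cite{CM}. In Section~\ref{sec:4} we show that the unipotent part of the
decomposition forces every piece of the cone on which it has an effect to be
semi-algebraic. This leads to Theorem~\ref{thm:1.1}. The corollary is deduced in
Section~\ref{sec:5}. Section~\ref{sec:6} proves Theorem~\ref{thm:1.2}, with a
recurrence argument taking the place of cocompactness.

\section{Cones and Thompson's metric}\label{sec:2}

Let $V$ be a finite-dimensional real vector space. A \emph{wedge} is a convex
subset of $V$ that is invariant under the positive scalars. A \emph{cone} is a
non-empty open wedge $C$ whose closure contains no line. We write $u\leq v$ if
$v-u\in\ol C$. The \emph{dual cone} $C^*\subseteq V^*$ consists of the functionals
that are strictly positive on $\ol C\setminus\{0\}$.

A linear map between two spaces with cones is \emph{positive} if it maps the
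closure of the first cone into the closure of the second. If $x\in C$, then every
$v\in V$ satisfies $-\lambda x\leq v\leq\lambda x$ for some $\lambda>0$. Hence a
positive map that vanishes at $x$ is zero, and a family of positive maps is
bounded if its values at $x$ are bounded.

\emph{Thompson's metric} on $C$ is
\[
\tau_C(x,y)=\min\{r\geq0\colon e^{-r}x\leq y\leq e^rx\}.
\]
We drop the subscript when the cone is $C$. Closed balls are compact and convex.
If $C=C_X$ and we identify $X$ with the set of rays in $C$, then
\begin{equation}\label{eq:2.1}
d_X([x],[y])=2\min_{\lambda>0}\tau(x,\lambda y).
\end{equation}
The group $\Aut(C)$ of linear automorphisms of $C$ preserves $\tau$, and
$\Coll(X)=\Aut(C)/\R_{>0}$. The action of $\Aut(C)$ on $C$ is proper: the sets
$\{g\colon\tau(gx,x)\leq R\}$ are compact. A subgroup $G$ is \emph{cocompact on
$C$} if every point of $C$ lies within some fixed distance of an orbit $Gx$.
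Vinberg's map \cite{Vi},
\begin{equation}\label{eq:2.2}
x\mapsto x^*=\int_{C^*}\alpha\,e^{-\alpha(x)}\,d\alpha\Big/
\int_{C^*}e^{-\alpha(x)}\,d\alpha,
\end{equation}
is an $\Aut(C)$-equivariant homeomorphism of $C$ onto $C^*$. So, a group that is
cocompact on $C$ is also cocompact on $C^*$.

We write $C=C_1\oplus C_2$ if $C=C_1+C_2$, where the $C_i$ are cones in
complementary non-zero subspaces. Each extreme ray of $\ol C$ then lies in one of
the two subspaces, so any two decompositions have a common refinement. It follows
that $C$ is the direct sum of indecomposable cones in a unique way, and that
$\Aut(C)$ permutes these \emph{summands}.

The following observation is essentially due to Vey \cite{Ve}.

\begin{lemma}\label{lem:2.1}
Let $K\subseteq\ol C$ be a wedge. If every point of $C$ lies within distance $R$
of $K\cap C$, then $C\subseteq K$.
\end{lemma}
\begin{proof}
Let $\xi$ span an extreme ray of $\ol C$, and let $x\in C$. For $\epsilon>0$ there
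is $y_\epsilon\in K$ with
$e^{-R}(\xi+\epsilon x)\leq y_\epsilon\leq e^R(\xi+\epsilon x)$. A limit point $y$
of $y_\epsilon$, as $\epsilon\to0$, satisfies $e^{-R}\xi\leq y\leq e^R\xi$, and so
is a positive multiple of $\xi$. Thus $\ol K$ contains all the extreme rays, and
$\ol K=\ol C$. As $K$ is convex, it contains $C$.
\end{proof}

We say that $G\subseteq\Aut(C)$ is \emph{full on $C$} if $\ol C$ is the only
closed $G$-invariant wedge in $\ol C$ that meets $C$. By Lemma~\ref{lem:2.1}, a
cocompact group is full on both $C$ and $C^*$. An \emph{exposed face} is a set
$\ol C\cap\ker\alpha$ with $\alpha\in\ol{C^*}$. It is \emph{non-trivial} if it
differs from $\{0\}$ and $\ol C$. A group is \emph{reducible} if it preserves a
subspace other than $\{0\}$ and $V$.

\begin{lemma}\label{lem:2.2}
If $G$ is reducible, and full on $C$ and on $C^*$, then $G$ preserves a
non-trivial exposed face of $\ol C$.
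\end{lemma}
\begin{proof}
Let $Y\neq\{0\},V$ be an invariant subspace. By fullness, $Y$ misses $C$ and its
annihilator $Y^\perp$ misses $C^*$. By the first fact and the Hahn--Banach
theorem, $K=Y^\perp\cap\ol{C^*}$ is not $\{0\}$. Take $\alpha$ in the relative
interior of $K$. Then $\ol C\cap\ker\alpha=\ol C\cap K^\perp$ is invariant. It is
non-trivial because $\alpha\neq0$ and $\alpha\notin C^*$.
\end{proof}

\begin{lemma}\label{lem:2.3}
A continuous map $\Phi\colon C\to C$ with $\sup_x\tau(\Phi(x),x)<\infty$ is
surjective.
\end{lemma}
\begin{proof}
Since balls are convex and compact, the straight-line homotopy from $\Phi$ to the
identity is proper. So, $\Phi$ has degree one.
\end{proof}

We shall use the standard facts that semi-algebraic sets have finitely many
connected components, and that sets defined from them by first-order formulae are
semi-algebraic. By Carath\'eodory's theorem, this includes convex hulls.

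\begin{lemma}\label{lem:2.4}
A closed cocompact subgroup $G$ of $\Aut(C)$ with finitely many connected
components is transitive on $C$. In particular, if $C$ is semi-algebraic and
$\Aut(C)$ is cocompact, then $C$ is homogeneous.
\end{lemma}
\begin{proof}
Let $K$ be a maximal compact subgroup of $G$. By averaging, $K$ fixes a point
$x\in C$. Abels's slice theorem \cite{Ab} states that a proper action of such a
group $G$ on a locally compact paracompact space admits a continuous equivariant
map to $G/K$. Composing with $gK\mapsto gx$, we get a continuous equivariant map
$\Phi\colon C\to Gx$. The function $\tau(\Phi(y),y)$ is invariant and continuous,
hence bounded. So, $Gx=C$ by Lemma~\ref{lem:2.3}. For the last statement, note
that $\Aut(C)$ is semi-algebraic if $C$ is.
\end{proof}

\section{Groups that preserve a face}\label{sec:3}

In this section $F$ is a non-trivial exposed face of $\ol C$. Its relative
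interior $F^\circ$ is a cone in $W=\mathrm{span}\,F$. Let $W'$ be the common
kernel of the functionals in $\ol{C^*}$ that vanish on $F$. Then
\begin{equation}\label{eq:3.1}
\{0\}\neq W\subseteq W'\neq V\quad\mbox{and}\quad\ol C\cap W'=F.
\end{equation}
Let $\pi\colon V\to V/W'$ be the quotient map. The functionals just mentioned
separate the points of $V/W'$, so $C'=\pi(C)$ is a cone. An automorphism $g$ of
$C$ that preserves $F$ also preserves $W$ and $W'$, and we denote the induced
automorphism of $C'$ by $g'$.

\begin{lemma}\label{lem:3.1}
If $\pi(v)\in C'$ and $w\in F^\circ$, then $v+tw\in C$ for all large $t$.
Moreover, if $\pi(v_1),\pi(v_2)\in C'$ and $w_1,w_2\in F^\circ$, then
\begin{equation}\label{eq:3.2}
\limsup_{t\to\infty}\tau(v_1+tw_1,v_2+tw_2)\leq
\max\{\tau_{F^\circ}(w_1,w_2),\tau_{C'}(\pi v_1,\pi v_2)\}.
\end{equation}
\end{lemma}
\begin{proof}
Consider the unit vectors $\alpha\in\ol{C^*}$ with $\alpha(v+tw)\leq0$. They form
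compact sets that decrease with $t$. If $\alpha$ lay in all of these sets, then
$\alpha(w)=0$. So, $\alpha$ would vanish on $F$ and on $W'$, which gives
$\alpha(v)>0$, a contradiction. Hence the sets are eventually empty, and the first
statement follows. If $r$ exceeds the right-hand side of (\ref{eq:3.2}), we can
apply the first statement to $e^rv_1-v_2$ and $e^rw_1-w_2$, and then again with
the indices exchanged.
\end{proof}

\begin{proposition}\label{prop:3.2}
Let $G$ be a closed subgroup of $\Aut(C)$ that preserves $F$. Suppose that there
exist $x\in C$, $w\in F^\circ$, $g_n\in G$ and $t_n\to\infty$ such that
\begin{equation}\label{eq:3.3}
\sup_n\tau(g_nx,x+t_nw)<\infty.
\end{equation}
Then there exist positive projections $P$ and $Q$ of $V$, and closed subgroups $N$
and $L$ of $G$, with the following properties.
\begin{enumerate}[(a)]
\item $P(V)=W$, $\ker Q=W'$ and $PQ=QP=0$. If $Z=Q(V)$, then
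$C_0=C\cap(W\oplus Z)$ equals $F^\circ\oplus Q(C)$.
\item $G=NL$, and every element of $L$ commutes with $P$ and $Q$.
\item $N$ is normal and connected, consists of unipotent maps, and acts trivially
on $W$ and on $V/W'$.
\item If $G$ is cocompact on $C$, then $L$ is cocompact on $C_0$.
\end{enumerate}
\end{proposition}
\begin{proof}
Write $x_t=x+tw$, and let $R$ be the supremum in (\ref{eq:3.3}). From
$e^{-R}x_{t_n}\leq g_nx\leq e^Rx_{t_n}$ we get
\begin{equation}\label{eq:3.4}
\frac{g_nx}{t_n}\leq e^R\Big(w+\frac{x}{t_n}\Big),\quad
g_n^{-1}x\leq e^Rx,\quad t_ng_n^{-1}w\leq e^Rx,\quad
g_n'\pi x\leq e^R\pi x.
\end{equation}
So, the four sequences of positive maps $g_n/t_n$, $g_n^{-1}$, $t_ng_n^{-1}|_W$
and $g_n'$ are bounded. After passing to a subsequence, they all converge. In
particular, $g_n|_W/t_n$ converges in $\Aut(F^\circ)$ and $g_n'$ converges in
$\Aut(C')$.

We first arrange that both of these limits are the identity. The numbers
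$\tau_{F^\circ}(t_mg_m^{-1}w,w)$ and $\tau_{C'}(\pi g_m^{-1}x,\pi x)$ are bounded
by some $R'$ independent of $m$. By (\ref{eq:3.2}),
\[
\limsup_{t\to\infty}\tau(g_m^{-1}x_t,x_{t/t_m})\leq R'\quad\mbox{for each }m.
\]
Choose $n(m)\geq m$ so large that $s_m=t_{n(m)}/t_m\geq m$ and
$\tau(g_m^{-1}x_{t_{n(m)}},x_{s_m})\leq R'+1$. Then $h_m=g_m^{-1}g_{n(m)}$
satisfies $\tau(h_mx,x_{s_m})\leq R+R'+1$, while $h_m|_W/s_m\to\id$ and
$h_m'\to\id$. We replace $(g_n,t_n)$ by $(h_n,s_n)$, enlarge $R$, and pass to a
subsequence again. We may thus assume that
\begin{equation}\label{eq:3.5}
g_n|_W/t_n\to\id,\quad g_n'\to\id,\quad g_n/t_n\to P,\quad g_n^{-1}\to Q
\end{equation}
for some positive maps $P$ and $Q$.

By (\ref{eq:3.4}) we have $0\leq Px\leq e^Rw$. As $F$ is a face, it follows that
$P(V)\subseteq W$. By (\ref{eq:3.5}), $P$ is a projection onto $W$. Let $u\in W'$
and $\epsilon>0$. Lemma~\ref{lem:3.1} gives
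$\pm u\leq\epsilon x_{t_n}\leq\epsilon e^Rg_nx$ for large $n$, and so
$\pm Qu\leq\epsilon e^Rx$. Hence $Qu=0$. Since $\pi Q=\pi$ by (\ref{eq:3.5}), $Q$
is a projection with kernel $W'$. Clearly $QP=0$, and
$PQ=\lim t_n^{-1}g_ng_n^{-1}=0$.

The sets $P(C)\subseteq F$ and $Q(C)\subseteq\ol C$ are open in $W$ and $Z$,
respectively. So, $C_0\subseteq F^\circ+Q(C)$. Conversely, let $w_1\in F^\circ$,
$y\in C$ and $0\neq\alpha\in\ol{C^*}$. Either $\alpha(w_1)>0$, or $\alpha$
vanishes on $W'$ and $\alpha(Qy)=\alpha(y)>0$. Thus $w_1+Qy\in C$, and (a) is
proved.

For $\gamma\in G$, put
\[
|\gamma|=\max\{\tau_{F^\circ}(\gamma w,w),\tau_{C'}(\gamma'\pi x,\pi x)\}.
\]
This number depends only on $\gamma|_W$ and $\gamma'$. By (\ref{eq:3.2}),
\begin{equation}\label{eq:3.6}
\limsup_{n\to\infty}\tau(g_n^{-1}\gamma g_nx,x)
\leq2R+\limsup_{n\to\infty}\tau(\gamma x_{t_n},x_{t_n})\leq2R+|\gamma|.
\end{equation}
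Let $\mathcal A\subseteq\mathrm{End}(V)$ be the linear span of $G$. The linear
maps $a\mapsto g_n^{-1}ag_n$ of $\mathcal A$ are bounded on a basis, so along a
subsequence they converge to an algebra endomorphism $\rho$ of $\mathcal A$. As
$G$ is closed and acts properly, (\ref{eq:3.6}) shows that
\begin{equation}\label{eq:3.7}
\rho(\gamma)\in G\quad\mbox{and}\quad\tau(\rho(\gamma)x,x)\leq2R+|\gamma|
\qquad\mbox{for all }\gamma\in G.
\end{equation}
By (\ref{eq:3.5}), $\rho(\gamma)$ and $\gamma$ induce the same maps on $W$ and on
$V/W'$. Therefore
\begin{align*}
P\rho(\gamma)&=\lim t_n^{-1}g_n\,g_n^{-1}\gamma g_n=\gamma P=\rho(\gamma)P,\\
\rho(\gamma)Q&=\lim g_n^{-1}\gamma g_n\,g_n^{-1}=Q\gamma=Q\rho(\gamma).
\end{align*}
It also follows that $|\rho(\gamma)|=|\gamma|$. So, (\ref{eq:3.7}) holds for every
power $\rho^j$, $j\geq1$, with the same bound.

The closure of $\{\rho^j\colon j\geq1\}$ is therefore a compact semigroup, and it
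contains an idempotent $\sigma$. Like the powers of $\rho$, the map $\sigma$ is
multiplicative and maps $G$ into $G$. Each $\sigma(\gamma)$ commutes with $P$ and
$Q$, and induces the same maps as $\gamma$ on $W$ and $V/W'$. Moreover, $\sigma$
is a limit of maps $a\mapsto k_i^{-1}ak_i$ with $k_i\in G$, because such limits
form a closed semigroup. Define
\[
L=\{\gamma\in G\colon\sigma(\gamma)=\gamma\}\quad\mbox{and}\quad
N=\{\gamma\in G\colon\sigma(\gamma)=\id\}.
\]
Writing $\gamma=(\gamma\sigma(\gamma)^{-1})\sigma(\gamma)$, we obtain (b).

The group $N$ is closed and normal, and acts trivially on $W$ and $V/W'$. If
$\nu\in N$, then $k_i^{-1}\nu k_i\to\id$, so $\nu$ is unipotent. For large $i$,
the element $k_i^{-1}\nu k_i$ lies in the identity component of the Lie group $N$.
This component is normal in $G$, and hence contains $\nu$. This proves (c).

Finally, suppose that $G$ is cocompact, and fix $x_0\in C_0$. There is $r$ such
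that, for each $y\in C_0$, we have $\tau(\nu\ell x_0,y)\leq r$ for some $\nu\in N$
and $\ell\in L$. Put $z=\ell x_0\in C_0$. Since $Q\nu=Q$, we get
$e^{-r}Qy\leq Qz\leq e^rQy$. Since $\nu$ fixes $W$ pointwise,
\[
Pz=\nu Pz\leq\nu z\leq e^ry\quad\mbox{and}\quad
Py=\nu^{-1}Py\leq\nu^{-1}y\leq e^rz.
\]
Applying $P$ gives $e^{-r}Py\leq Pz\leq e^rPy$. Thus $\tau(z,y)\leq r$, which
proves (d).
\end{proof}

By (c) and Engel's theorem, $N=\exp\mathfrak n$, where $\mathfrak n$ is a Lie
algebra of nilpotent operators. In particular, $N$ is semi-algebraic.

\section{Cocompact groups of isometries}\label{sec:4}

The next lemma shows that two cones cannot be linked by a semi-algebraic family of
positive maps unless they are semi-algebraic themselves.

\begin{lemma}\label{lem:4.1}
Let $A\subseteq V_1$ and $B\subseteq V_2$ be cones, and let
$L\subseteq\Aut(A)\times\Aut(B)$ be cocompact on $A\oplus B$. Let $\mathcal Q$ be
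a semi-algebraic set of positive maps from $V_1$ to $V_2$ that contains a non-zero
map, and is invariant under $q\mapsto\ell_2q\ell_1^{-1}$ for all
$(\ell_1,\ell_2)\in L$. If $L$ is irreducible on $V_2$, then $B$ is
semi-algebraic. If $L$ is irreducible on $V_1$, then $A$ is semi-algebraic.
\end{lemma}
\begin{proof}
Suppose that $L$ is irreducible on $V_2$. Let $\mathcal K$ be the wedge generated
by $\mathcal Q$, and fix $a\in A$. The images of the maps in $\mathcal Q$ span a
non-zero invariant subspace. So, there are $q_1,\dots,q_m\in\mathcal Q$ whose
images together span $V_2$. Put $q=\sum q_i$. If $\beta\in\ol{B^*}$ vanishes at
$qa$, then each positive functional $\beta q_i$ vanishes at $a$ and is zero, so
that $\beta=0$. Hence $qa\in B$.

By cocompactness there is $R$ such that, for each $b\in B$, some
$(\ell_1,\ell_2)\in L$ satisfies $\tau_A(\ell_1a,a)\leq R$ and
$\tau_B(\ell_2qa,b)\leq R$. The point $\ell_2q\ell_1^{-1}a$ of $\mathcal Ka$ then
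lies within distance $2R$ of $b$. By Lemma~\ref{lem:2.1}, $B$ is the interior of
the semi-algebraic set $\mathcal Ka$.

For the second statement, apply the first to the transposed maps and the cones
$B^*$ and $A^*$. It shows that $A^*$, and hence $A$, is semi-algebraic.
\end{proof}

\begin{theorem}\label{thm:4.2}
Let $C$ be an indecomposable cone. If some cocompact subgroup $G$ of $\Aut(C)$ is
reducible, then $C$ is semi-algebraic and homogeneous.
\end{theorem}
\begin{proof}
By Lemma~\ref{lem:2.4}, it is enough to show that $C$ is semi-algebraic. We use
induction on $\dim V$, there being nothing to prove in dimension one. We may
replace $G$ by its closure.

By Lemma~\ref{lem:2.2}, $G$ preserves a non-trivial exposed face $F$. Condition
(\ref{eq:3.3}) holds by cocompactness, so we can use Proposition~\ref{prop:3.2}
and its notation. If $x_0\in C_0$, then $Gx_0\subseteq NC_0$. Therefore
Lemma~\ref{lem:2.1} gives
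\begin{equation}\label{eq:4.1}
C=\mathrm{conv}\,(NC_0).
\end{equation}
As $N$ is semi-algebraic, it suffices to prove that each indecomposable summand of
$C_0$ is semi-algebraic.

Suppose that a summand $D$ is not, and let $V_D$ be its span. Since
$C_0=F^\circ\oplus Q(C)$, the space $V_D$ lies in $W$ or in $Z$. Let $L_0$ be the
finite-index subgroup of $L$ that preserves every summand of $C_0$. It is
cocompact on $C_0$, and hence on every sum of summands. By the induction
hypothesis, $L_0$ is irreducible on $V_D$. Let $E\colon V\to V_D$ be the
composition of $P+Q$ with the projection along the other summands of $C_0$. Then
$E$ is a positive projection that commutes with $L_0$. We claim that
\begin{equation}\label{eq:4.2}
EY=YE=0\quad\mbox{for all }Y\in\mathfrak n.
\end{equation}

Assume first that $V_D\subseteq W$. Then $YE=0$, as $N$ is trivial on $W$. If
(\ref{eq:4.2}) fails, let $k\geq1$ be the largest integer such that $EY^k\neq0$
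for some $Y\in\mathfrak n$. For every $Y\in\mathfrak n$, the map
\[
EY^k=\lim_{s\to\infty}k!\,s^{-k}E\exp(sY)
\]
is positive. It vanishes on $W$, so if it also vanishes on $Z$, then it vanishes
at $x_0$ and is zero. Thus $\{EY^k|_Z\colon Y\in\mathfrak n\}$ is a semi-algebraic
set of positive maps from $Z$ to $V_D$ that contains a non-zero map. It is
invariant under $L_0$, because $L_0$ normalises $\mathfrak n$. Lemma~\ref{lem:4.1},
applied to $Q(C)$ and $D$, shows that $D$ is semi-algebraic, contrary to our
assumption.

Now assume that $V_D\subseteq Z$. Then $E=EQ$, and $Y(V)\subseteq W'$ for all
$Y\in\mathfrak n$. So, $EY=0$. If (\ref{eq:4.2}) fails, let $k\geq1$ be the
largest integer such that $Y^kE\neq0$ for some $Y\in\mathfrak n$. As before, each
$Y^kE$ is positive. By (\ref{eq:3.1}), it maps $\ol D$ into $\ol C\cap W'=F$. We
apply Lemma~\ref{lem:4.1} to $D$, $F^\circ$ and
$\{Y^k|_{V_D}\colon Y\in\mathfrak n\}$, and reach the same contradiction. This
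proves (\ref{eq:4.2}).

By (\ref{eq:4.2}), $N$ commutes with $E$. The map $\id-E$ sends $C_0$ into
$\ol C$, so it sends $NC_0$ into $\ol C$, and by (\ref{eq:4.1}) it is positive. As
both $E$ and $\id-E$ are non-zero positive projections, we have
$C=E(C)\oplus(\id-E)(C)$. This is impossible, since $C$ is indecomposable.
\end{proof}

Even if $\Aut(C)$ is irreducible, it has a reducible cocompact subgroup as soon as
its identity component is larger than the scalars.

\begin{lemma}\label{lem:4.3}
Let $C$ be a cone, and let $\mathfrak g$ be the Lie algebra of $\Aut(C)$.
\begin{enumerate}[(i)]
\item Either some finite-index subgroup of $\Aut(C)$ is reducible, or
$\mathfrak g=\R\,\id\oplus\m\mathfrak s$ with $\mathfrak s=[\mathfrak g,\mathfrak g]$ semisimple or zero.
\item If $\Aut(C)$ is cocompact and $\mathfrak g\neq\R\,\id$, then $\Aut(C)$ has a
reducible cocompact subgroup.
\end{enumerate}
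\end{lemma}
\begin{proof}
Let $\mathfrak r$ be the radical of $\mathfrak g$. It contains $\id$. By Lie's
theorem, some character $\lambda\colon\mathfrak r\to\mathbb C$ has a non-zero
eigenspace $V_\lambda$ in $V\otimes\mathbb C$. The group $\Aut(C)$ permutes the
finitely many characters with this property. So, a finite-index subgroup preserves
$(V_\lambda+\ol{V_\lambda})\cap V$, and we may assume that this space is $V$. If
$\lambda$ is not real, then $\lambda(\mathfrak r)=\mathbb C$. In this case
$\mathfrak r$ contains a complex structure $J$, and $-\id=\exp(\pi J)$ preserves
$C$, which is absurd. So, $\lambda$ is real and $\mathfrak r=\R\,\id$. This proves
(i).

For (ii), we may assume that $\mathfrak g=\R\,\id\oplus\mathfrak s$ with
$\mathfrak s\neq0$ semisimple. Let $S$ be the connected group with Lie algebra
$\mathfrak s$. If $S$ is compact, then its fixed space is non-zero, proper and
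$\Aut(C)$-invariant. Otherwise, take an Iwasawa decomposition
$\mathfrak s=\mathfrak k+\mathfrak a+\mathfrak u$. The algebra $\mathfrak u\neq0$
consists of nilpotent operators. So, its common kernel is a non-zero proper
subspace, and its normaliser $G$ in $\Aut(C)$ is reducible. The nilpotent parts of
all Iwasawa decompositions are conjugate under the compact group
$K=\exp\mathfrak k$. Hence $\Aut(C)=KG=GK$, and $G$ is cocompact.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:1.1}]
Suppose that $\Isom(X)$ acts cocompactly. By Walsh's theorem \cite{Wa}, so does
$\Coll(X)$, and therefore $\Aut(C_X)$ is cocompact on $C_X$. A finite-index
subgroup preserves every indecomposable summand $D$, so $\Aut(D)$ is cocompact on
$D$.

If $\dim\Aut(D)>1$, then $D$ is semi-algebraic and homogeneous by
Lemma~\ref{lem:4.3} and Theorem~\ref{thm:4.2}. The same is true if $D$ is a
half-line. Let $H$ be the sum of all these summands. Every other summand is the
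cone over an indecomposable Hilbert geometry $X_i$ for which $\Coll(X_i)$ is
discrete and acts cocompactly. By \cite{Wa} again, $\Isom(X_i)$ is discrete too.

Conversely, for a cone of the stated form, $\Aut(H)\times\prod_i\Aut(C_{X_i})$ is
cocompact.
\end{proof}

\section{Convex affine manifolds}\label{sec:5}

Theorem~\ref{thm:1.1} has the following affine counterpart.

\begin{theorem}\label{thm:5.1}
Let $\Omega\subseteq\R^m$ be an open convex set that contains no line, and suppose
that its group of affine automorphisms acts cocompactly. Then $\Omega$ is affinely
isomorphic to
\[
\Omega_0\times C_{X_1}\times\dots\times C_{X_r},
\]
where $\Omega_0$ is a semi-algebraic, affinely homogeneous convex domain, possibly
a point, and the $X_i$ are divisible. The affine subspace spanned by
$\Omega_0\times\{0\}$ is invariant under all affine automorphisms of $\Omega$.
\end{theorem}
\begin{proof}
Let $C\subseteq\R^{m+1}$ be the cone over $\Omega\times\{1\}$, and let $s$ be the
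last coordinate. The group $G$ of automorphisms of $C$ that multiply $s$ by a
scalar is cocompact. Decompose $C$ as in the proof of Theorem~\ref{thm:1.1}. Then
$H$ is semi-algebraic and $\Aut(C)$-invariant, and the $C_{X_i}$ are not
homogeneous.

By Theorem~\ref{thm:4.2}, the finite-index subgroup of $G$ that preserves each
summand is irreducible on the span of $C_{X_i}$. This span has dimension at least
two, so it meets the invariant hyperplane $\ker s$ non-trivially, and hence lies
in it. We obtain the required product with $\Omega_0=H\cap\{s=1\}$. The
automorphisms of $H$ that multiply $s$ by a scalar form a closed, semi-algebraic,
cocompact group. By Lemma~\ref{lem:2.4} this group is transitive on $H$, and so
$\Omega_0$ is affinely homogeneous.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:1.3}]
Let $\Omega/\Gamma$ be a closed convex affine manifold of dimension $n$ with a
parallel volume form. Goldman and Hirsch \cite{GH} proved that, for any closed
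affine manifold with a parallel volume form, the Zariski closure of the affine
holonomy group is transitive on $\R^n$. So, $\Gamma$ preserves no non-empty proper
algebraic subset of $\R^n$.

Write $\Omega=\R^k\times\Omega'$, where $\Omega'$ contains no line, and suppose
that $k<n$. The group $\Gamma$ acts on $\Omega'$ by affine maps, and cocompactly.
Apply Theorem~\ref{thm:5.1} to $\Omega'$. If $r\geq1$, then $\Gamma$ preserves the
proper affine subspace spanned by $\R^k\times\Omega_0\times\{0\}$. If $r=0$, then
$\Omega$ is semi-algebraic, and $\Gamma$ preserves the Zariski closure of
$\partial\Omega$, which has dimension $n-1$. Both cases are impossible, so
$\Omega=\R^n$.
\end{proof}

\section{Quotients of finite volume}\label{sec:6}

Let $X$ be an $n$-dimensional Hilbert geometry with cone $C\subseteq V$. We
measure volume by the $n$-dimensional Hausdorff measure of $d_X$. Throughout this
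section, $\Gamma\subseteq\Coll(X)$ is a discrete group such that $X/\Gamma$ has
finite volume, and $G$ is its preimage in $\Aut(C)$. So, $G$ is closed, and its
identity component consists of the positive scalars.

The fixed points of a non-trivial collineation form a null set. Hence there is a
Borel set $\Delta$ that meets almost every $\Gamma$-orbit exactly once. For an
invariant Borel set $A$, let $m(A)$ be the volume of $A\cap\Delta$. Suppose that
$\Phi$ is an equivariant $\kappa$-Lipschitz map from $X$ to an $n$-dimensional
Hilbert geometry on which $\Gamma$ also acts faithfully and discretely. If $A$ is
open and invariant, then the translates of $\Phi(A\cap\Delta)$ cover $\Phi(A)$ up
to a null set. Therefore
\begin{equation}\label{eq:6.1}
m(\Phi(A))\leq\kappa^nm(A).
\end{equation}
The following lemma is our substitute for cocompactness.

\begin{lemma}\label{lem:6.1}
Let $b\colon C\to\ol C\setminus\{0\}$ be $G$-equivariant. Suppose that, for some
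$\kappa\geq1$,
\begin{equation}\label{eq:6.2}
b(x)\leq x\quad\mbox{and}\quad b(y)\leq e^{\kappa\tau(x,y)}b(x)\qquad
\mbox{for all }x,y\in C.
\end{equation}
\begin{enumerate}[(i)]
\item For each $x\in C$ there are $g_t\in G$, $t>0$, such that
$\tau(g_tx,x+tb(x))$ is bounded.
\item If $b(C)\subseteq C$, then $b(C)$ is dense in $C$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\Phi_t(x)=x+tb(x)$. This map is $G$-equivariant, and $\kappa$-Lipschitz for
$\tau$ whatever the value of $t$. Since $x\leq\Phi_t(x)\leq(1+t)x$, it is
surjective by Lemma~\ref{lem:2.3}. By (\ref{eq:2.1}), it induces a surjective,
equivariant, $\kappa$-Lipschitz map of $X$, which we also denote by $\Phi_t$.

Choose a compact set $K\subseteq X$ such that $A=X\setminus\Gamma K$ satisfies
$(1+\kappa^n)m(A)<m(X)$. If $\Phi_t(K)$ missed $\Gamma K$, then
$\Gamma K\subseteq\Phi_t(A)$ by surjectivity. Then (\ref{eq:6.1}) would give
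$m(X)\leq(1+\kappa^n)m(A)$. So, $\Phi_t(K)$ meets $\Gamma K$ for every $t$. Lifting
to $C$, we find $g_t\in G$, and points $y_t$ and $z_t$ in a fixed compact subset of
$C$, with $g_tz_t=\Phi_t(y_t)$. Then
$\tau(g_tx,\Phi_t(x))\leq\tau(x,z_t)+\kappa\tau(y_t,x)$, which proves (i).

For (ii), let $\epsilon>0$, and let $A$ now be the set of points of $X$ at distance
more than $\epsilon$ from the image of $b(C)$ in $X$. For each $x$, the ray through
$\Phi_t(x)$ tends to the ray through $b(x)$ as $t\to\infty$. Since $m(X)$ is
finite, dominated convergence gives $m(\Phi_t^{-1}(A))\to0$. By surjectivity and
(\ref{eq:6.1}), $m(A)=0$. As $A$ is open, it is empty.
\end{proof}

\begin{lemma}\label{lem:6.2}
The group $G$ is full on $C$ and on $C^*$. If $G$ preserves a non-trivial exposed
face, then condition (\ref{eq:3.3}) holds for that face.
\end{lemma}
\begin{proof}
Let $K\neq\{0\}$ be a closed $G$-invariant wedge in $\ol C$, of dimension $k$. Let
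$b(x)$ be the centroid of $K_x=\{v\in K\colon v\leq x\}$. The map $b$ is
equivariant, takes values in the relative interior of $K$, and satisfies
$b(x)\leq x$. If $\tau(x,y)=r$, then $e^{-r}K_x\subseteq K_y\subseteq e^rK_x$, so
\[
\int_{K_y}v\,dv\leq e^{(k+1)r}\int_{K_x}v\,dv\quad\mbox{and}\quad
\int_{K_y}dv\geq e^{-kr}\int_{K_x}dv.
\]
Hence (\ref{eq:6.2}) holds with $\kappa=2k+1$. If $K$ is a face, then
Lemma~\ref{lem:6.1}(i) gives (\ref{eq:3.3}) with $w=b(x)$. If $K$ meets $C$, then
its relative interior lies in $C$, and $K=\ol C$ by Lemma~\ref{lem:6.1}(ii). So,
$G$ is full on $C$.

The numerator and denominator in (\ref{eq:2.2}) are order-reversing and
homogeneous in $x$. The same estimate therefore shows that $x\mapsto x^*$ is
Lipschitz for Thompson's metrics, and so also for the Hilbert metrics. By
(\ref{eq:6.1}), the quotient of the dual geometry by $\Gamma$ has finite volume.
Hence $G$ is full on $C^*$ too.
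\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:1.2}]
Finite-index subgroups of $\Gamma$ satisfy the same hypotheses as $\Gamma$. So, for
the first statement it is enough to show that $G$ is irreducible. If it is not,
then Lemmas~\ref{lem:6.2} and~\ref{lem:2.2} allow us to apply
Proposition~\ref{prop:3.2}. The group $N$ is connected and unipotent, and hence
trivial. So, $G=L$ preserves the subspace $W\oplus Z$, which meets $C$. By
fullness, $W\oplus Z=V$. Thus $C=F^\circ\oplus Q(C)$, which contradicts
indecomposability.

It follows that every finite-index subgroup of $\Aut(C)$ is irreducible. By
Lemma~\ref{lem:4.3}(i), the Lie algebra of $\Aut(C)$ is
$\R\,\id\oplus\mathfrak s$, with $\mathfrak s$ semisimple or zero. If
$\mathfrak s=0$, then $\Coll(X)$ is discrete, and so is $\Isom(X)$ by \cite{Wa}.
Assume that $\mathfrak s\neq0$, and let $S$ be the corresponding connected group,
which is closed in $\mathrm{GL}(V)$. Let $(\mathcal S,d)$ be the symmetric space of
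Cartan involutions of $\mathfrak s$. The group $\Aut(C)$ acts on it by isometries,
and the stabiliser $K_o$ in $S$ of a point $o$ is a maximal compact subgroup.

We first construct an $\Aut(C)$-equivariant Lipschitz map
$o\colon C\to\mathcal S$. Let $\mathcal P$ be the symmetric space of inner products
on $V$, and put
\[
q_x(v,v)=\int_{C^*}\alpha(v)^2e^{-\alpha(x)}\,d\alpha\Big/
\int_{C^*}e^{-\alpha(x)}\,d\alpha.
\]
The map $x\mapsto q_x$ from $C$ to $\mathcal P$ is equivariant, and it is Lipschitz
by the estimate used in Lemma~\ref{lem:6.2}. By a theorem of Mostow \cite{Mo},
there is $q\in\mathcal P$ for which $Y\mapsto-Y^{\mathsf T}$ restricts to a Cartan
involution $o_0$ of $\mathfrak s$. The normaliser $\mathcal N$ of $\mathfrak s$ in
$\mathrm{GL}(V)$ contains $\Aut(C)$, is algebraic, and is stable under
transposition. Hence $\mathcal Nq$ is a closed, connected, totally geodesic
submanifold of $\mathcal P$. The nearest-point projection onto it is
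$\mathcal N$-equivariant and $1$-Lipschitz. The map $gq\mapsto go_0$ from
$\mathcal Nq$ to $\mathcal S$ is well defined, smooth and equivariant, and so is
Lipschitz. We let $o$ be the composition of these three maps.

Next, for $p\in\mathcal S$, define
\[
T_p=\int_Se^{-c\,d(p,sp)}\,s\,ds\in\mathrm{End}(V).
\]
Here $ds$ is Haar measure, and $c$ is a constant large enough for the integral to
converge. The map $T_p$ sends $C$ into $C$, and its image is fixed pointwise by
$K_p$. Moreover, $gT_pg^{-1}=T_{gp}$ for $g\in\Aut(C)$, and
$T_{p'}x\leq e^{2c\,d(p,p')}T_px$ for $x\in C$. So, $b_0(x)=T_{o(x)}x$ is an
equivariant map of $C$ into itself that is Lipschitz for $\tau$. Let $b(x)$ be the
largest multiple of $b_0(x)$ with $b(x)\leq x$. Then $b$ is equivariant and
Lipschitz, and hence satisfies (\ref{eq:6.2}). Write $K=K_{o_0}$, and let $V^K$ be
its fixed space. Lemma~\ref{lem:6.1}(ii) shows that
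\begin{equation}\label{eq:6.3}
SV^K\cap C\mbox{ is dense in }C.
\end{equation}

Decompose $V=V_1\oplus\dots\oplus V_l$ into irreducible $S$-modules. None of them
is trivial, since the fixed space of $S$ is $\Aut(C)$-invariant. So,
$\dim V_j\geq2$ for each $j$. We recall why $\dim V_j^K\leq1$. Let $\Pi$ be the
average over $K$. By the polar decomposition, the operators $\Pi s\Pi$, $s\in S$,
are symmetric for $q$. They span an algebra, so they commute. If $V_j^K\neq\{0\}$,
they have a common eigenvector $v\in V_j^K$, and
$V_j^K=\Pi(\mathrm{span}\,Sv)=\R v$.

If two of the modules $V_j$ were isomorphic, then, after identifying them, the two
corresponding components of any vector in $SV^K$ would be linearly dependent. This
contradicts (\ref{eq:6.3}). So, the $V_j$ are pairwise non-isomorphic, and
$\Aut(C)$ permutes them. As its finite-index subgroups are irreducible, $l=1$.
Therefore $V^K$ is a line. By (\ref{eq:6.3}), the group $\R_{>0}S$ has a dense
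orbit in $C$. The orbit is closed, because the action is proper, and so it is all
of $C$.

Finally, identify $V^*$ with $V$ by means of $q$. The group $\R_{>0}S$ is stable
under transposition, so by (\ref{eq:2.2}) it is also transitive on $C^*$. Both $C$
and $C^*$ meet the line $V^K$, necessarily in the same half-line. Hence $C=C^*$,
and $C$ is symmetric.
\end{proof}

Theorem~\ref{thm:1.1} does not list the divisible sets, which remain unclassified.
It does allow results about them to be carried over to all Hilbert geometries with
a cocompact isometry group. For example, together with Zimmer's rank rigidity
theorem \cite{Zi}, it shows that such a geometry, if indecomposable, is either
homogeneous or a divisible set of rank one in the sense of Islam \cite{Is}.

\end{document}
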